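# David matings of polynomials with Hecke groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which polynomials with connected Julia set have a David mating with a Hecke group: exactly those for which some fixed external ray lands at a repelling point. The same criterion holds for anti-polynomials and anti-Hecke groups. No assumption is made on critical recurrence, renormalization, local connectivity or irrationally indifferent cycles. In particular, the Bullett–Freiberger conjecture holds for every polynomial with no fixed point of multiplier 1. The main ingredient is an area estimate: the points whose orbits ever come within distance $r$ of a given repelling periodic point form a set of area $O(r^a)$.

## 1. Introduction

An algebraic correspondence can carry a polynomial and a Fuchsian group in one dynamical plane. Bullett and Penrose [BP] found the first examples. Bullett and Freiberger [BF] conjectured that every degree $d$ polynomial with connected Julia set can be mated with the Hecke group $\mathcal H_{d+1}\cong\mathbb Z/2*\mathbb Z/(d+1)$.

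### From parabolic maps to polynomials

The Hecke group has a cusp, while a polynomial expands outside its filled Julia set. For this reason, the general realization theorems concern parabolic maps. Put
$$B_d(z)=\frac{(d+1)z^d+(d-1)}{(d-1)z^d+(d+1)}.$$
Let $\mathcal F_d^+$ be the class of degree $d$ rational maps $R$ with a marked, completely invariant parabolic basin on which $R$ is conformally conjugate to $B_d|_{\mathbb D}$. Define the class $\mathcal F_d^-$ of anti-rational maps in the same way, using $z\mapsto B_d(\bar z)$. Write $\mathcal K(R)$ for the complement of the marked basin.

**Theorem 1.1** ([LMM, Theorem A], [BLLM, Main Theorem]). *Every $R\in\mathcal F_d^+$ (respectively $\mathcal F_d^-$) can be mated with the Hecke (respectively anti-Hecke) group. That is, there is a $d{:}d$ algebraic correspondence that acts as the group on an invariant simply connected domain and has, on the complement, a branch quasiconformally hybrid equivalent to $R$.*

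What remains is to pass from polynomials to these parabolic maps. A *David homeomorphism* is an orientation-preserving $W^{1,1}_{\rm loc}$ homeomorphism $\Phi$ whose dilatation $K_\Phi$ exceeds $t$ only on a set of spherical area $O(e^{-at})$, for some $a>0$.

**Definition 1.2.** An (anti-)polynomial $P$ is *David equivalent* to $R\in\mathcal F_d^\pm$ if there is a David homeomorphism $\Phi$ of $\widehat{\mathbb C}$ such that:

- $\Phi$ carries the filled Julia set $\mathcal K(P)$ onto $\mathcal K(R)$, and $\bar\partial\Phi=0$ a.e. on $\mathcal K(P)$;
- $\Phi$ conjugates $P$ to $R$ on $\mathcal K(P)$, and on a neighborhood of $\mathcal K(P)$ minus a finite set.

A mating of such an $R$ with the group is called a *David mating* of $P$ with the group.

In a David mating, a branch of the correspondence is topologically conjugate to $P|_{\mathcal K(P)}$, conformally on the interior. It is therefore a mating in the sense of [BF].

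### Main results

**Theorem A.** *Let $P$ be a polynomial (respectively, an anti-polynomial) of degree $d\ge2$ with connected Julia set. Then $P$ has a David mating with the Hecke (respectively, anti-Hecke) group if and only if some fixed external ray of $P$ lands at a repelling point.*

A fixed ray of a polynomial lands at a repelling point or at a fixed point of multiplier 1. This gives the following.

**Corollary.** *The Bullett–Freiberger conjecture holds for every polynomial with connected Julia set and no fixed point of multiplier $1$.*

The corollary covers Cremer, Siegel and infinitely renormalizable polynomials of every degree. It rests on the next estimate, in which $|\cdot|$ denotes area.

**Theorem B.** *Let $P$ be an (anti-)polynomial with connected Julia set, and let $\beta$ be a repelling periodic point. There are $C,a>0$ such that, for $0<r<1$,*
$$\big|\{z:\ |P^n(z)-\beta|<r\text{ for some }n\ge0\}\big|\le Cr^a .$$

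Critical orbits are allowed to accumulate at $\beta$, and the Julia set may have positive area.

Two limitations should be stated. First, if all fixed rays land at parabolic points, Theorem A excludes a David mating, and we do not decide whether a less regular mating exists. Second, to treat irrationally indifferent cycles we use the a priori bounds of the preprint [DLZ], in the form of Theorem 3.1. For maps without such cycles, Section 3 and Lemmas 4.1–4.2 are not needed.

### Earlier work

Haïssinsky [Ha] introduced David surgery at a repelling point that is not accumulated by critical orbits. For quadratic maps, see Bullett–Haïssinsky [BH], Bullett–Lomonaco [BL] and Petersen–Roesch [PR].

In arbitrary degree, Lyubich, Mazor and Mukherjee [LMM, Theorem C] obtained David matings for semi-hyperbolic anti-polynomials. Their proof uses that the basin of infinity is a John domain. Luo, Lyubich and Mukherjee [LLM] mated geometrically finite maps, as well as finitely renormalizable maps all of whose cycles are repelling. For the latter class they use puzzle rigidity in place of David surgery. The lack of a David estimate for general polynomials is also noted in [LuMM].

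### Proof ideas and organization of the paper

Section 2 proves the area estimate, assuming that $\beta$ has small *nice* neighborhoods (cf. [RL]). First entry maps to these neighborhoods have bounded degree, and a definite fraction of the area is lost at each scale, much as in porosity arguments [PRo].

Sections 3 and 4 construct the neighborhoods. If they did not exist, $\beta$ would lie in a nondegenerate invariant continuum. By a fixed point theorem from [BFMOT], the only serious possibility is that this continuum reaches a Cremer point or a Siegel boundary.

To exclude this, Section 3 builds a continuum through the indifferent point on which the map is injective. We use a maximum principle in parameter space to reduce to the polynomials treated in [DLZ]. The idea of such a reduction is due to Buff, Chéritat and Roesch [BCR], who applied it to the conformal radius. Section 4 joins this continuum to infinity by a set whose orbit avoids $\beta$. The construction adapts the coding trees of Przytycki and Zdunik [PZ] and Lyubich's count of inverse branches [Ly].

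Section 5 carries out the surgery, following the model of [Ha], and proves Theorem A.

## 2. Nice domains and the area estimate

Let $P$ be a polynomial of degree $d$ with a repelling fixed point $\beta$. Put
$$X_r=\bigcup_{k\ge0}P^{-k}(\mathbb D(\beta,r)),$$
and let $U_r$ be the component of $X_r$ containing $\beta$.

**Proposition 2.1.** *If $\operatorname{diam}U_r\to0$ as $r\to0$, then $|X_r|=O(r^a)$ for some $a>0$.*

We first record a distortion estimate.

**Lemma 2.2.** *For each $N$ there is $C_N$ with the following property. Let $W$ be a bounded simply connected domain, and let $h:W\to\mathbb D(y,s)$ be a proper holomorphic map of degree at most $N$. Let $h(z)=y$ and $\rho=\operatorname{dist}(z,\partial W)$. If $t\le\frac12$ and $E\subset\mathbb D(y,ts)$ is measurable, then*
$$|h^{-1}(E)\cap\mathbb D(z,C_Nt^{1/N}\rho)|\ge C_N^{-1}\rho^2s^{-2}|E|.$$

*Proof.* Assume $y=0$ and $s=1$. Write $h=b\circ\varphi^{-1}$, where $\varphi:(\mathbb D,0)\to(W,z)$ is conformal and $b$ is a Blaschke product fixing $0$. The moduli of the $b$-preimages of a point $w$ have product $|w|$. So each $w\in E$ has a preimage in $\{|\zeta|\le t^{1/N}\}$. On that disk $|b'|$ is bounded, and Koebe's theorem gives $|\varphi'|\asymp\rho$ and $|\varphi(\zeta)-z|\lesssim\rho|\zeta|$. Now change variables. ∎

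### 2.1. First entry maps

Let $g$ be the inverse branch of $P$ fixing $\beta$. Fix $r$ so small that $U=U_r$ is compactly contained in a disk about $\beta$ on which $P$ is injective and $g$ is a contraction. Put
$$V_m=g^m(U),\qquad Y_m=\bigcup_{k\ge0}P^{-k}(V_m).$$
Since $g(U)$ is a connected subset of $X_r$ containing $\beta$, we have $V_{m+1}\subset V_m$.

The orbit of $\partial U$ avoids $X_r$, so the orbit of $\partial V_m$ avoids $V_m$. Consequently:

$$\text{a connected set that meets $V_m$ and is mapped into $V_m$ by an iterate lies in $V_m$.}\tag{2.1}$$

Choose $m_0$ so that every critical orbit meeting $V_{m_0}$ meets every $V_n$.

**Lemma 2.3.** *Let $m\le n$, and suppose the orbit of $z$ first enters $V_n$ at time $k$. Let $\Omega\subset V_m$ be a simply connected domain containing $P^k(z)$, and let $W$ be the component of $P^{-k}(\Omega)$ containing $z$. Then:*

1. *$P^i(W)\cap V_n=\emptyset$ for $0\le i<k$.*
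2. *If $m=n$, then $P^k:W\to\Omega$ has degree at most $2^{d-1}$.*
3. *If $m\ge m_0$, its degree is bounded by a constant $N(n)$.*

*Proof.* (1) Suppose $W'=P^i(W)$ meets $V_n$. Put $j=k-i$ and $l=\min(j,n-m)$. By (2.1), the sets $W',P(W'),\dots,P^l(W')$ all lie in $V_m$. Hence $W'\subset g^l(V_m)$.

If $l=n-m$, then $P^i(z)\in V_n$. If $l=j$, then $P^i(z)=g^j(P^k(z))\in V_n$. Both contradict the choice of $k$.

(2) By (1), a critical point in $P^i(W)$, $i<k$, first enters $V_n$ at time $k-i$. So each critical point lies in at most one of these simply connected domains.

(3) A critical point in $P^i(W)$ enters $V_m$, and hence also $V_n$. By (1), its first entry time to $V_n$ is at least $k-i$. So $k-i$ is bounded in terms of $n$. ∎

### 2.2. Loss of area at every scale

**Lemma 2.4.** *There are $n_0$ and $c>0$ such that, for every $x\in U$ and $\delta=\operatorname{dist}(x,\partial U)$,*
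$$|\mathbb D(x,\delta/2)\setminus Y_{n_0}|\ge c\delta^2.$$

*Proof.* Choose $n>m_0$ and $s>0$ with $\mathbb D(y,s)\subset V_{m_0}$ for all $y\in V_n$. Let $N=N(n)$, and fix $t\le\frac12$ with $C_Nt^{1/N}\le\frac18$.

The Fatou set is open and dense, and each compact subset of it misses $Y_m$ for large $m$. By compactness, there is $n_0\ge n$ such that the sets $\mathbb D(y,ts)\setminus Y_{n_0}$, $y\in V_n$, have area bounded below.

Let $z\in U\cap Y_n$ have first entry $y=P^k(z)\in V_n$. Let $W\ni z$ be the corresponding pullback of $\mathbb D(y,s)$. By (2.1), $W\subset U$, so
$$\rho_z:=\operatorname{dist}(z,\partial W)\le\operatorname{dist}(z,\partial U).$$
By Lemma 2.3(1), a point of $W$ whose $P^k$-image is outside $Y_{n_0}$ is itself outside $Y_{n_0}$. Lemmas 2.2 and 2.3(3) therefore give
$$|\mathbb D(z,\rho_z/8)\setminus Y_{n_0}|\ge c'\rho_z^2,$$
with $c'>0$ independent of $z$.

For $z\in\mathbb D(x,\delta/4)\cap Y_n$, these disks lie in $\mathbb D(x,\delta/2)$. The Vitali covering lemma yields
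$$|\mathbb D(x,\delta/2)\setminus Y_{n_0}|\gtrsim|\mathbb D(x,\delta/4)\cap Y_n|.$$
The remaining points of $\mathbb D(x,\delta/4)$ are already outside $Y_{n_0}$. ∎

*Proof of Proposition 2.1.* Let $z\in Y_m$ first enter $V_m$ at time $k$. Put $x=P^{k+m}(z)\in U$ and $\delta=\operatorname{dist}(x,\partial U)$. Pull $\mathbb D(x,\delta)$ back along the orbit to a domain $W\ni z$. The last $m$ steps are inverted by $g^m$. So Lemma 2.3(2) shows that $P^{k+m}:W\to\mathbb D(x,\delta)$ has degree at most $2^{d-1}$.

Let $z'\in W$, and suppose $x'=P^{k+m}(z')\notin Y_{n_0}$. Then $z'\in Y_m\setminus Y_{m+n_0}$, for the following reasons.

- Before time $k$, the orbit of $z'$ avoids $V_m$.
- It then runs through the points $g^j(x')\notin V_{j+n_0}$, for $j=m,\dots,0$.
- Afterwards it avoids $V_{n_0}$.

By Lemmas 2.2 and 2.4, $z$ is thus the center of a disk in which $Y_m\setminus Y_{m+n_0}$ has density bounded below, uniformly in $z$ and $m$. The Vitali lemma gives a constant $c>0$ with
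$$|Y_m\setminus Y_{m+n_0}|\ge c|Y_m|.$$
So $|Y_m|$ decays exponentially. Finally, $V_m$ contains a disk about $\beta$ of radius comparable to $|P'(\beta)|^{-m}$. ∎

## 3. Injective continua at indifferent points

### 3.1. A uniform inequality on Siegel disks

Call $\theta$ *eventually golden* if all but finitely many of its partial quotients equal 1. Fix such a $\theta$ and an integer $D\ge3$. For $t\in\mathbb C^{D-1}\setminus\{0\}$, put
$$f_t(z)=e^{2\pi i\theta}\int_0^z\prod_i(1-t_iw)\,dw .$$
These are all the nonlinear polynomials of degree at most $D$ that fix $0$ with this multiplier. The critical points are $c_i=1/t_i$, where $c_i=\infty$ is allowed. Scaling $t$ conjugates $f_t$ by a linear map.

Let $\Delta_t$ be the Siegel disk at $0$. By Zhang's theorem [Zh], it is a quasidisk with constant depending only on $\theta$ and $D$, and its boundary contains a critical point.

It follows that $\overline{\Delta_t}$ depends continuously on $t$. Indeed, the conformal radii are locally bounded above and below. By compactness of quasiconformal maps, any limit of these disks is a rotation domain with a critical point on its boundary, and so is the whole Siegel disk.

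Call $t$ a *Zakeri parameter* if all the $c_i$ lie on $\partial\Delta_t$. We use the following a priori bound.

**Theorem 3.1** ([DLZ, Theorem A], extending [DL]). *There is $K$, depending on $D$ but not on $\theta$, with the following property. For every Zakeri parameter $t$, the set $\overline{\Delta_t}$ lies in a closed $K$-quasidisk on whose interior $(f_t|_{\Delta_t})^{-1}$ extends to a branch of $f_t^{-1}$.*

The quasidisk is the pseudo-Siegel disk $\widehat Z^{-1}$. In [DLZ] the conclusion is worded as follows: $\widehat Z^{-1}$ is a uniform quasidisk, almost invariant under $f_t$, on which $f_t$ is injective. We use almost invariance in the backward direction, as in [DL]: the fjords that are filled in to form $\widehat Z^{-1}$ contain no critical values, so $\widehat Z^{-1}$ pulls back conformally.

**Proposition 3.2.** *There is $C=C(D)$ such that, for all eventually golden $\theta$ and all $t\neq0$,*
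$$\|t\|^{D-1}|z-w|^D\le C\,|f_t(z)-f_t(w)|\qquad(z,w\in\overline{\Delta_t}).$$
*Here $\|t\|$ is the Euclidean norm.*

*Proof.* The inequality is invariant under scaling.

**Step 1: Zakeri parameters.** Scale so that the leading coefficient has modulus 1, that is, $\prod|t_i|=D$. The filled Julia set is connected and has capacity 1, so $|c_i|\le4$. Hence $\|t\|$ is bounded in terms of $D$.

For $z,w\in\Delta_t$, join $f_t(z)$ to $f_t(w)$ inside the quasidisk by an arc of diameter $s\le C(K)|f_t(z)-f_t(w)|$. The inverse branch carries this arc to an arc from $z$ to $w$. The latter arc has capacity at most $s^{1/D}$, so $|z-w|\le4s^{1/D}$.

**Step 2: a function on parameter space.** Fix $\rho<1$, and let $\varphi_t:(\mathbb D,0)\to(\Delta_t,0)$ be a Riemann map. Define
$$u(t)=(D-1)\log\|t\|+\max_{z,w\in\varphi_t(\overline{\mathbb D(0,\rho)})}\log\left|\frac{(z-w)^D}{f_t(z)-f_t(w)}\right|.$$
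The quotient is holomorphic on $\Delta_t^2$, and $u$ is a continuous function on $\mathbb P^{D-2}$. It suffices to show that its maximum is attained at a Zakeri parameter, and then to let $\rho\to1$.

Suppose a maximum point $t^0$ is not Zakeri. Then $I=\{i:c_i\in\partial\Delta_{t^0}\}$ has at most $D-2$ elements. Take a small closed ball $N$ about $t^0$ in an affine chart. We choose it so that, throughout $N$, the points $c_i$ with $i\in I$ are finite and no other critical point lies on the Siegel boundary.

Choose $\epsilon>0$ so that $(D-1)\log\|t\|-\epsilon|t-t^0|^2$ is strictly plurisubharmonic on $N$. Put
$$\tilde u=u-\epsilon|t-t^0|^2,\qquad M=\max_{\partial N}\tilde u<\tilde u(t^0).$$

**Step 3: imposing critical relations.** Consider subsets $A\subset N$ defined by imposing, for each $j$ in some $J\subset I$, one relation $f_t^{k}(c_j)=f_t^{l}(c_j)$ with $k\ne l$. Among those with $\max_A\tilde u>M$, choose one with $|J|$ maximal. The choice $J=\emptyset$ is admissible.

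Let $t^*$ be a maximum point of $\tilde u|_A$. It lies in the interior of $N$. At $t^*$, some $c_i$ with $i\in I$ lies on the Siegel boundary. It is not preperiodic, so $i\notin J$.

Thus $|J|\le D-3$, and $A$ has positive dimension at $t^*$. Take a nonconstant holomorphic disk $s\mapsto t(s)$ in $A\cap\{\tilde u>M\}$, centered at $t^*$. By maximality of $J$, the point $c_i$ is not preperiodic anywhere on this disk.

The orbit of $c_i$, together with $0$, is therefore a holomorphic motion. By the $\lambda$-lemma, the closure of the orbit is, for every $s$, an invariant Jordan curve around $0$. Its inside is bounded and forward invariant, and so lies in $\Delta_{t(s)}$. Since the curve contains $c_i$, it equals $\partial\Delta_{t(s)}$.

Normalize $\varphi_{t(s)}(1)=c_i$. The boundary values
$$\varphi_{t(s)}(e^{2\pi ik\theta})=f_{t(s)}^k(c_i)$$
are holomorphic in $s$. By the Poisson formula, so is $\varphi_{t(s)}(\zeta)$ for each $\zeta\in\mathbb D$.

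Hence $\tilde u(t(s))$ is the sum of a subharmonic function and the pullback of a strictly plurisubharmonic one. It cannot have a maximum at the center, which is a contradiction. ∎

### 3.2. Passing to the limit

Write $\widehat Q$ for the union of a continuum $Q$ with its bounded complementary components.

Let $F$ be a polynomial with an irrationally indifferent fixed point $\alpha$ of rotation number $\theta$. By changing only the linear term at $\alpha$, choose polynomials $F_n\to F$ with eventually golden rotation numbers $\theta_n\to\theta$. Let $\Delta_n$ be their Siegel disks, and let $c_n\in\partial\Delta_n$ be critical points. Some component $\Delta_n'\ne\Delta_n$ of $F_n^{-1}(\Delta_n)$ has $c_n$ on its boundary.

Pass to a subsequence so that $c_n\to c$ and, in the Hausdorff metric,
$$\overline{\Delta_n}\to H,\qquad\overline{\Delta_n'}\to Q.$$
Then $H$ and $Q$ are continua, $\alpha\in H$, $c\in H\cap Q$, and $F(H)=F(Q)=H$.

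**Proposition 3.3.**

1. *$F$ is injective on $H$. The set $H$ meets no attracting basin and contains no repelling periodic point.*
2. *Each noncritical $x\in H$ has a neighborhood in which $F_n^{-1}(\overline{\Delta_n})$ and $\overline{\Delta_n}$ coincide for all large $n$.*
3. *$Q\cap H$ consists of critical points.*
4. *No orbit of $F$ visits $\widehat Q$ infinitely often.*

*Proof.* (1) Injectivity follows from Proposition 3.2. Attracting basins persist under perturbation, so they miss $H$. In particular, no critical point in $H$ is periodic.

Suppose $p\in H$ is a repelling fixed point of $F^k$, and let $p_n\notin\overline{\Delta_n}$ be its continuation. Let $z_n$ be a point of $\overline{\Delta_n}$ nearest to $p_n$, and let $w_n\in\overline{\Delta_n}$ satisfy $F_n^k(w_n)=z_n$. Then $z_n\to p$, and injectivity forces $w_n\to p$. But then $w_n$ is nearer to $p_n$ than $z_n$ is, a contradiction.

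(2) Otherwise, along a subsequence, there are points $z_n\to x$ outside $\overline{\Delta_n}$ and points $w_n\in\overline{\Delta_n}$ with $F_n(z_n)=F_n(w_n)$. Injectivity gives $w_n\to x$, so $x$ is critical.

(3) This follows from (2).

(4) We have $\widehat Q\cap\mathcal J(F)\subset Q$. After its first visit to $\widehat Q$, an orbit in the Julia set stays in $H$. Its later visits are therefore at critical points of $H$, and none of these is periodic. This proves (4) for orbits in the Julia set.

Suppose an orbit in the Fatou set visits $\widehat Q$ infinitely often. The visits accumulate at a point of $\widehat Q$, which by the previous paragraph is not parabolic. So $\widehat Q$ meets a periodic attracting or Siegel component $\Omega$.

If $Q\cap\Omega=\emptyset$, then $\partial\Omega\subset\widehat Q$, again contradicting the previous paragraph. So there is $z\in Q\cap\Omega$. Since $F(z)\in H$, the component $\Omega$ is a Siegel disk. Then $z$ is recurrent, so $z\in H$. By (3) it is critical, which is absurd. ∎

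## 4. Existence of small nice domains

### 4.1. A barrier from the indifferent point to infinity

Keep the notation of §3.2, and assume that $\mathcal J(F)$ is connected. Let $\beta$ be a repelling fixed point of $F$.

**Lemma 4.1.** *There is a closed connected set $\Gamma$, the union of a continuum and an external ray, such that:*

- *$\Gamma$ meets $H$, and every point of $\Gamma\cap H$ is mapped to a critical point by some iterate;*
- *the forward orbit of $\Gamma$ stays outside a neighborhood of $\beta$.*

*Proof.* **Step 1: a tree of continua.** Let $c_{-i}$ be the backward orbit of $c$ in $H$. Each critical orbit passes through $c$ at most once. So we may fix $i$ such that $x_1=c_{-i}$ and $x_2=c_{-i-1}$ are not postcritical. Put $G=F^{i+2}$.

Let $\Theta_1$ be the component of $F^{-i}(Q)$ containing $x_1$, and let $\Theta_2$ be the component of $F^{-i-1}(Q)$ containing $x_2$. Since $G(\Theta_j)=H$, we can choose $x_{jk}\in\Theta_j$ with $G(x_{jk})=x_k$.

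We have $x_{1k}\ne x_{2k}$. Otherwise their common $F^{i+1}$-image would lie in $Q\cap H$, and $x_k$ would be postcritical.

For nonempty words $w$ in $\{1,2\}$, continue inductively. Let $\Theta_{jw}$ be the component of $G^{-1}(\Theta_w)$ containing $x_{jw}$. Choose $x_{jwk}\in\Theta_{jw}$ with
$$G(x_{jwk})=x_{wk},\qquad x_{1wk}\neq x_{2wk}.$$
This is possible even if $\Theta_{1w}=\Theta_{2w}$, because that component then has degree at least two and $x_{wk}$ is a regular value.

Thus $\Theta_w$ contains $x_w$, $x_{w1}$ and $x_{w2}$, and distinct words of equal length give distinct points.

By Proposition 3.3(4), there is $l$ such that $\widehat\Theta_u$ contains no postcritical point when $|u|=l$. For a large $L$, choose Jordan neighborhoods $N_u$ of these sets that contain no critical value of $G^L$.

**Step 2: discarding bad words.** Call $w=vu$, with $|u|=l$, *regular* if a branch of $G^{-|v|}$ on $N_u$ sends $x_u$ to $x_w$. That branch maps $\Theta_u$ onto $\Theta_w$. For fixed $u$ and $|v|$, the images of $N_u$ are pairwise disjoint. They all lie in a fixed bounded set.

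We forbid two kinds of words.

(i) *Irregular words $jw$ with $w$ regular.* For such a word, the image of $N_u$ corresponding to $w$ contains a critical value of $G$. So the number of these words of each length is bounded independently of $L$, and there are none of length at most $L$.

(ii) *Regular words $w$ of length $n\ge L'$ with $|(G^{n-l})'(x_w)|<(6/5)^n$.* By Koebe's theorem and comparison of areas, there are $O((36/25)^n)$ of them.

Let $b_n$ be the number of forbidden words of length $n$. Choosing first $L$ and then $L'$ large, we arrange that $\sum b_n(2/3)^{n-1}\le\frac14$.

We use a standard count of Golod–Shafarevich type (cf. [Mi]). Let $a_n$ be the number of words of length $n$ with no forbidden subword. Then
$$a_{n+1}\ge2a_n-\sum_kb_ka_{n+1-k}.$$
Whenever $\sum b_n(2/3)^{n-1}\le\frac12$, induction gives $a_{n+1}\ge\frac32a_n$. Hence the set $S$ of infinite words with no forbidden subword is nonempty.

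Every subword of length at least $l$ of a word $\omega\in S$ is regular. By (ii) and Koebe's theorem, $\operatorname{diam}\Theta_{\omega|n}=O((5/6)^n)$. So the limit $\pi(\omega)=\lim x_{\omega|n}$ exists. Writing $\sigma$ for the shift, we have
$$G\circ\pi=\pi\circ\sigma,\qquad |G^j(x_{\omega|n})-G^j(\pi(\omega))|\le C(5/6)^{n-j}\quad(0\le j<n).\tag{4.1}$$

**Step 3: avoiding $\beta$ and the critical points.** Fix $z\in\pi(S)$. We claim that the words in $\pi^{-1}(z)$ have $O(2^{n/4})$ prefixes of length $n$.

Reconstruct such a prefix from right to left. By (4.1), both letters can occur at position $j+1$ only if $G$ fails to be injective on $\mathbb D(G^j(z),C(5/6)^{n-j})$. Given $\epsilon>0$, for all but boundedly many $j$ this requires $G^j(z)$ to be $\epsilon$-close to a critical point.

The points $x_w$ lie in no attracting basin, so neither does $z$. Hence only nonperiodic critical points are involved. For small $\epsilon$, visits to their $\epsilon$-neighborhoods have frequency below $\frac14$. This proves the claim.

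Now also forbid all these prefixes, at a single large length $n$, for $z=\beta$ and for each critical point $z$ of $G$. The sum in Step 2 stays below $\frac12$. We obtain a nonempty subshift $S'\subset S$ such that the compact invariant set $\Lambda=\pi(S')$ contains neither $\beta$ nor a critical point.

Since $\log|G'|$ is Lipschitz near $\Lambda$, condition (ii) and (4.1) give $|(G^n)'|\gtrsim(6/5)^n$ on $\Lambda$. So for small $\delta$, the inverse branches along orbits in $\Lambda$ are defined on $\delta$-disks and contract exponentially.

**Step 4: closing up.** Fix $m$ with $C(5/6)^m\ll\delta$. By the pigeonhole principle, there are $\omega\in S'$ and arbitrarily large $n$ such that $\omega$ and $\sigma^n\omega$ share their first $m$ letters. Let $\psi$ be the branch of $G^{-n}$ on $\Omega=\mathbb D(\pi(\sigma^n\omega),\delta)$ that sends the center to $\pi(\omega)$.

Then $\psi(\Omega)\Subset\Omega$. So $\psi$ has an attracting fixed point $p$, which is a repelling periodic point of $G$. Its cycle stays close to $\Lambda$, and so avoids $\beta$.

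By (4.1), $\psi(x_{\omega|m})=x_{\omega|n+m}$. Both of these points belong to the continuum
$$\Sigma=\bigcup_{m\le k<n+m}\Theta_{\omega|k}\subset\Omega .$$
Let $\Gamma$ be the union of a periodic external ray landing at $p$ and the continuum
$$\bigcup_{1\le k<m}\Theta_{\omega|k}\ \cup\ \bigcup_{j\ge0}\psi^j(\Sigma)\ \cup\ \{p\}.$$
It contains $x_{\omega|1}\in H$.

Every point of this continuum other than $p$ is eventually mapped into $Q$, and $p\notin H$. By Proposition 3.3(3), the points of $\Gamma\cap H$ are therefore precritical.

The forward orbit of $\Gamma$ lies in the union of $H$ and finitely many images of $\Gamma$. This set is closed. It does not contain the fixed point $\beta$, because $\beta$ lies neither in $H$ nor in the cycle of $p$. ∎

### 4.2. The limit of the nice domains

Let $P$ be a polynomial with connected Julia set, and let $\beta$ be a repelling fixed point at which a fixed ray lands. In the notation of Section 2, put
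$$Z=\bigcap_{r>0}\overline{U_r}.$$
This is a compact connected set containing $\beta$. Since $P(U_r)\subset U_{Cr}$, we have $P(Z)\subset Z$.

We will repeatedly use the following observation: *a set whose forward orbit avoids a neighborhood of $\beta$ misses $U_r$ for small $r$.* For instance, it shows that $Z\subset\mathcal J(P)$.

**Lemma 4.2.** *Let $F$ be an iterate of $P$ with an irrationally indifferent fixed point, and let $H$ be as in §3.2. Then $Z\cap H=\emptyset$.*

*Proof.* Suppose $x\in Z\cap H$. Replacing $x$ by a forward iterate, we may assume that its $F$-orbit contains no critical point. The orbit then misses the set $\Gamma$ of Lemma 4.1.

Since $\theta_n\to\theta\notin\mathbb Q$, there is $L$ with the following property for all large $n$. For any $b,\xi\in\partial\Delta_n$, each open arc of $\partial\Delta_n$ between $\xi$ and $F_n(\xi)$ contains one of the backward iterates $b_0,\dots,b_{-L}\in\partial\Delta_n$ of $b$.

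Put $\Gamma^*=\bigcup_{j\le L}F^{-j}(\Gamma)$. This closed set contains neither $x$ nor $F(x)$. Choose a closed disk $\Omega$ about $x$ on which Proposition 3.3(2) applies, and such that $\Omega\cup F(\Omega)$ misses $\Gamma^*$.

Fix $r$ such that $U_r$ misses $\Gamma^*\cup H$. Since $x\in Z$, there is $y$ very close to $x$ with both $y$ and $F(y)$ in $U_r$. Join them by a path $\gamma\subset U_r$.

For large $n$, let $\xi$ be a point of $\overline{\Delta_n}$ nearest to $y$. Concatenate the four paths
$$[\xi,y],\qquad\gamma,\qquad[F(y),F_n(y)],\qquad F_n([y,\xi]).$$
The result is a path $\gamma_n$ from $\xi$ to $F_n(\xi)$. By Proposition 3.3(2), it avoids $\overline{\Delta_n}$ except at its ends. It lies in a compact set $E$ that is independent of $n$ and disjoint from $\Gamma^*$.

On the other hand, for large $n$, any given neighborhood of $\Gamma$ contains a path from some $b\in\partial\Delta_n$ to infinity that otherwise avoids $\overline{\Delta_n}$. Lift it by $F_n^j$ starting at $b_{-j}$, for $0\le j\le L$. If the neighborhood is thin enough, these lifts miss $E$.

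So each $b_{-j}$ is joined to infinity outside $\overline{\Delta_n}\cup\gamma_n$. But $\gamma_n$ separates one of the two arcs between $\xi$ and $F_n(\xi)$ from infinity. This contradicts the choice of $L$. ∎

We need two known results.

- **[BFMOT, §7.5].** Let $Z\subset\mathcal J(P)$ be compact, connected and nonseparating, with $P(Z)\subset Z$. If a fixed external ray lands at every fixed point in $Z$, then $Z$ is a single point.
- **[RY].** Bounded attracting and parabolic Fatou components of polynomials are Jordan domains.

**Proposition 4.3.** *$Z=\{\beta\}$.*

*Proof.* We verify the hypotheses of the first result.

**$Z$ does not separate the plane.** A bounded complementary component of $Z$ would be a Fatou component. By Sullivan's theorem, some bounded periodic component $\Omega$ would then satisfy $\partial\Omega\subset Z$.

If $\Omega$ is a Siegel disk, the associated continuum $H$ contains both its center and a critical point. So $H$ meets $\partial\Omega$, contrary to Lemma 4.2.

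Otherwise $\Omega$ is a Jordan domain, and its return map is conjugate to a Blaschke product of degree at least two. Choose two repelling periodic points $p_1,p_2\in\partial\Omega\setminus\{\beta\}$. Join them by a crosscut whose ends are invariant under the local inverse branches, and add periodic external rays landing at $p_1$ and $p_2$.

The forward orbit of this curve avoids a neighborhood of $\beta$. So $U_r$ lies on one side of it for small $r$. This is impossible, since $\partial\Omega\subset Z$ has points on both sides.

**A fixed ray lands at every fixed point $p\in Z$.** This holds for $\beta$ by assumption. By Lemma 4.2, any other $p$ is repelling or parabolic, so finitely many periodic rays land at it.

Suppose none of these rays is fixed. They miss $U_r$ for small $r$, so $Z\setminus\{p\}$ lies in a single sector between them. Near $p$, the map $P$ sends that sector into a different one. This contradicts $P(Z)\subset Z$. ∎

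*Proof of Theorem B.* Take a holomorphic iterate $P^k$ that fixes every point of the cycle of $\beta$, as well as the rays landing there. If a $P$-orbit enters $\mathbb D(\beta,r)$, then the corresponding $P^k$-orbit comes within $Cr$ of some point of the cycle. Apply Propositions 4.3 and 2.1 to $P^k$ at each of these points. ∎

## 5. David surgery and the proof of Theorem A

### 5.1. The external model

Let $A(z)=z^d$, and write $z=e^{-\tau}$ for $z\in\mathbb D\setminus\{0\}$. Consider the cones at $1$ given by
$$S_n=\{e^{-\tau}:\ |\operatorname{Im}\tau|\le\operatorname{Re}\tau\le d^{-n},\ \tau\ne0\}.$$

**Lemma 5.1.** *There is a locally quasiconformal homeomorphism $h:\mathbb D\to\mathbb D$, commuting with complex conjugation, such that:*

1. *$h^{-1}\circ B_d\circ h=A$ outside the union of $S_0$ and a compact subset of $\mathbb D$;*
2. *near $1$, the map $h^{-1}\circ B_d\circ h$ sends $S_0$ into $S_0$, and it tends to $1$ at $1$;*
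3. *for $n\ge1$, we have $K_h(z)\le Cn$ unless the $A$-orbit of $z$ meets $S_n$.*

*Proof.* **Two invariant domains.** Put
$$T_1=\{0\}\cup\{e^{-\tau}:\ \operatorname{Re}\tau>\min(|\operatorname{Im}\tau|,1),\ |\operatorname{Im}\tau|\le\pi\}.$$
Normalize the attracting Fatou coordinate $\zeta$ of $B_d$ by $\zeta(0)=-\frac12$. Its inverse $\chi$ extends univalently to $\mathbb C\setminus(-\infty,-\frac12]$. For large $M$, put
$$\Pi=\{\operatorname{Re}\zeta\le0,\ |\operatorname{Im}\zeta|\le M\},\qquad T_2=\chi(\mathbb C\setminus\Pi).$$

Each $T_i$ is a forward invariant Jordan domain that contains the critical value and touches the circle only at $1$. The boundaries end at $1$ in the *tails*
$$\tau=d^{-x}(1\pm i)\quad\text{and}\quad\zeta=-x\pm iM,\qquad x\ge0,$$
respectively. For $x\ge1$, both maps act on the tails by $x\mapsto x-1$. The rest of each boundary is mapped into the domain.

**The map on $T_1$.** Define $h:\overline{T_1}\to\overline{T_2}$ on the tails by preserving $x$ and orientation. For large $x$, map the segment $\{\tau=d^{-x}(1+iy):|y|\le1\}$ at constant speed onto the arc of the circle $|\zeta|=|x+iM|$ that lies outside $\Pi$.

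The $x$- and $y$-derivatives of $\zeta$ have sizes comparable to $1$ and $x$, and they are asymptotically orthogonal. So the dilatation is $O(x)$.

Extend $h$ to the remaining compact part of $\overline{T_1}$ by a piecewise smooth quasiconformal map with $h(0)=B_d(0)$.

**The first pullback.** The sets $T_1'=A^{-1}(T_1)$ and $T_2'=B_d^{-1}(T_2)$ are Jordan domains that touch the circle at the $d$-th roots of unity. Lift $h$ to a homeomorphism $h':\overline{T_1'}\to\overline{T_2'}$ with
$$B_d\circ h'=h\circ A,\qquad h'(1)=1.$$
The maps $h$ and $h'$ agree on the tails for $x\ge1$.

Set $h=h'$ on $\partial T_1'$, and also in $T_1'$ near the roots of unity other than $1$. What remains of $T_1'\setminus T_1$ is a piecewise smooth Jordan region with positive angles, compactly contained in $\mathbb D$. Fill it in quasiconformally.

**Further pullbacks.** The domains $\mathbb D\setminus\overline{T_i}$ are simply connected and contain no critical value. Match their $d$ inverse branches in cyclic order, and extend $h$ by the relation $B_d\circ h=h\circ A$.

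Every orbit eventually enters $T_i$, so this defines a homeomorphism of $\mathbb D$. Pulling back does not change the dilatation, so (1)–(3) follow. All the choices can be made symmetric under conjugation. ∎

### 5.2. Existence of the mating

Suppose a fixed ray of $P$ lands at a repelling point $\beta$. Let $\kappa:\mathbb D\to\widehat{\mathbb C}\setminus\mathcal K(P)$ be the Böttcher map that conjugates $z^d$ (or $\bar z^d$) to $P$ and sends $(0,1)$ to this ray. In the antiholomorphic case, read $B_d(\bar z)$ for $B_d(z)$ below.

The cone $S_0$ lies within bounded hyperbolic distance of the radius, so $\kappa$ tends to $\beta$ along it. Since $\beta$ is repelling, there is $q<1$ with
$$\kappa(S_n)\subset\mathbb D(\beta,Cq^n).$$

Put $\Psi=h\circ\kappa^{-1}$, and define
$$\widetilde P=\begin{cases}P&\text{on }\mathcal K(P),\\ \Psi^{-1}\circ B_d\circ\Psi&\text{elsewhere.}\end{cases}$$
By Lemma 5.1, $\widetilde P$ is continuous and equals $P$ in a neighborhood of $\mathcal K(P)\setminus\{\beta\}$.

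Let $\mu$ be the Beltrami coefficient of $\Psi$ on the basin of infinity, extended by zero on $\mathcal K(P)$. It is $\widetilde P$-invariant.

By Lemma 5.1(3), the dilatation of $\mu$ exceeds $Cn$ only at points whose $P$-orbits enter $\mathbb D(\beta,Cq^n)$. By Theorem B, these points form a set of area $O(q^{an})$. So $\mu$ satisfies the David condition.

David's theorem ([Da], [AIM, Theorem 20.6.2]) provides a David homeomorphism $\Phi$ with coefficient $\mu$. Put
$$R=\Phi\circ\widetilde P\circ\Phi^{-1}.$$

On the image of the basin, $\Psi\circ\Phi^{-1}$ is conformal and conjugates $R$ to $B_d$.

Near a noncritical point of $\mathcal K(P)\setminus\{\beta\}$, the maps $\Phi$ and $\Phi\circ P$ are David solutions of the same Beltrami equation. (In the antiholomorphic case, take the complex conjugate of $\Phi\circ P$.) By the factorization theorem [AIM, Theorem 20.4.19], $R$ is (anti)holomorphic there.

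The finitely many remaining points are removable, so $R$ is (anti-)rational of degree $d$.

The set $\Phi(\mathcal J(P))$ is perfect and completely invariant, and periodic points are dense in it. It is therefore the Julia set of $R$. Consequently, the image of the basin of infinity is a Fatou component on which $R$ is conjugate to $B_d$. Thus $R\in\mathcal F_d^\pm$, and $P$ is David equivalent to $R$. Theorem 1.1 now supplies the mating.

### 5.3. Necessity of the condition

Let $\Phi$ be a David equivalence from $P$ to some $R\in\mathcal F_d^\pm$, normalized to fix $\infty$. Let $\beta$ be the preimage of the marked parabolic point.

The map $\Phi$ induces a homeomorphism between the prime end circles of the two basins. This homeomorphism conjugates the induced circle maps on a dense set, and hence everywhere. The attracting axis of $R$ defines a fixed prime end. By Lindelöf's theorem, a fixed ray of $P$ lands at $\beta$.

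Suppose that $\beta$ is parabolic. Near $\beta$, the basin of infinity lies in horizontal strips in the repelling Fatou coordinates. So the set $E_r=\mathbb D(\beta,2r)\setminus\mathcal K(P)$ has area $O(r^3)$. The David condition gives
$$\int_{E_r}K_\Phi=O(r^3\log(1/r)).$$

Let $u$ equal $0$ on $\mathbb D(\beta,r)$ and $1$ outside $\mathbb D(\beta,2r)$, with $|\nabla u|\le1/r$. The function $v=u\circ\Phi^{-1}$ belongs to $W^{1,2}_{\rm loc}$, and
$$\int_{\mathbb C\setminus\mathcal K(R)}|\nabla v|^2\le\int_{E_r}K_\Phi|\nabla u|^2=O(r\log(1/r)).$$

On the other hand, the marked basin of $R$ contains a sector with vertex $\Phi(\beta)$. By David's distortion estimate [Da], $\Phi(\mathbb D(\beta,r))$ contains the disk about $\Phi(\beta)$ of radius $\exp(-C\log^2(1/r))$.

So, for small $r$, the function $v$ rises from $0$ to $1$ along every radius of the sector outside that disk. By the Cauchy–Schwarz inequality, its energy in the sector is at least $c/\log^2(1/r)$. This is a contradiction as $r\to0$.

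Hence $\beta$ is repelling, and Theorem A is proved. ∎
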